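\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\renewcommand\P{\mathbb P}
\renewcommand\t{\mathfrak t}
\renewcommand\O{\mathcal O}
\renewcommand\L{\mathcal L}
\newcommand\D{\mathcal D}
\newcommand\A{\mathcal A}
\newcommand\QH{\mathcal Q}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Spec{\operatorname{Spec}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}[Prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[Prop]{Definition}
\numberwithin{equation}{section}
\title[Crepant resolutions of spherical varieties]{Crepant resolutions of spherical varieties are derived equivalent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove the conjecture of Bondal and Orlov for spherical varieties: all projective crepant resolutions have the same derived category, and it embeds into the derived category of every projective equivariant resolution.
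\end{abstract}
\maketitle

\section{Introduction}
We work over $\C$. Let $G$ be a connected reductive group. We write $D^b(X)$ for the bounded derived category of coherent sheaves on $X$.

A normal $G$-variety is {\it spherical} if a Borel subgroup has an open orbit in it. Some spherical homogeneous spaces have a canonical smooth completion. Indeed, Losev proved in \cite{Lo} that the Demazure embedding of a selfnormalizing spherical subalgebra is smooth. A general spherical variety $Y$, however, is singular and has no preferred resolution. Even its {\it crepant} resolutions, those whose canonical bundle is pulled back from $Y$, need not be isomorphic. Bondal and Orlov conjectured in \cite{BO} that uniqueness is restored on passing to derived categories.

Many basic flops are spherical. Among them are the toric flops, the flops of determinantal varieties, the stratified Mukai flops between cotangent bundles of Grassmannians, and the flops attached to flag varieties with two projective bundle structures. Our main result treats all of them at once. A functor or a subcategory is called {\it $Y$-linear} if it respects tensoring with perfect complexes on $Y$.

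\begin{Thm}\label{Thm_main}
Let $Y$ be a quasi-projective spherical $G$-variety, and let $Y_1\to Y$, $Y_2\to Y$ be projective $G$-equivariant resolutions. If $Y_1$ is crepant, then there is a fully faithful $Y$-linear functor $D^b(Y_1)\to D^b(Y_2)$. If $Y_2$ is crepant too, this functor is an equivalence.
\end{Thm}

A projective crepant resolution is automatically equivariant, being a small modification of an equivariant $\mathbb Q$-factorial terminalization. One step of the proof gives the following.

\begin{Thm}\label{Thm_fec}
Every smooth projective spherical variety has a full exceptional collection. In particular, so does the Demazure embedding of any selfnormalizing spherical subalgebra.
\end{Thm}

Both theorems are due to Kawamata in the toric case, \cite{Ka1}, \cite{Ka2}. The conjecture of Bondal and Orlov is also known for threefolds \cite{Bri}, locally for symplectic resolutions \cite{Kal}, for stratified Mukai flops of type $A$ \cite{CKL}, and for quotients of quasi-symmetric representations \cite{HLS}. The analogous embedding statement for arbitrary inequalities of canonical classes is false, \cite{ZZ}. Theorem \ref{Thm_fec} was proved for flag varieties by Samokhin and van der Kallen, \cite{SK}, and for some horospherical varieties in \cite{GPPS}.

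Dubrovin \cite{Du}, Kontsevich (see \cite{KKPY}) and Halpern-Leistner \cite{HL2} predicted that the eigenvalues of quantum multiplication govern semiorthogonal decompositions. The idea that this should imply derived equivalence of flops is in \cite{HL2}. For toric Fano varieties such decompositions come from the mirror, see \cite{W}. We construct them without a mirror. For large equivariant parameters of a two-dimensional torus they are given by the windows of \cite{HL1}, which are categorical analogues of the stable envelopes of \cite{MO}. We continue them to the zero parameter by a Hartogs type argument. The estimate behind it is a maximum principle for an analogue of the support property of \cite{KS}. Our formalism is modelled on Picard--Lefschetz theory \cite{Se} and on wall-crossing with twisted masses \cite{GMN}.

Section 2 introduces the formalism, and Section 3 proves the continuity principle. Sections 4 and 5 produce the boundary data for it. Section 6 contains the input from quantum cohomology. The theorems are proved in Section 7.

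\section{Preliminaries}
Below $X$ is a smooth projective variety and $T$ is a torus of rank one or two. It acts on $X$ with finite kernel and with finitely many fixed points, $n(X)$ in number. Let $M$ be the character lattice, $\t$ the Lie algebra, and $\D=D^b_T(X)$. All $\Hom$'s are taken in all degrees, and exceptional objects are considered up to shift. For $p\in X^T$ let $\Psi_p$ be the multiset of weights of $T_p^*X$.

In rank two the lines $\psi=0$, $\psi\in\bigcup_p\Psi_p$, are called {\it walls}. A {\it wall component} is a component of the fixed locus of the corresponding subtorus. We call the action {\it tame} if every wall component is a point, $\P^1$ or a toric surface.

Suppose $X$ is spherical. By \cite{Br}, Subsection 7.1, a maximal torus of $G$ has finitely many fixed points, and each component of the fixed locus of a subtorus of codimension one is a point, $\P^1$, $\P^2$ or a rational ruled surface. Assume that the image of the maximal torus in $\operatorname{Aut}X$ has rank at least two. Then a general subtorus of rank two, containing a given general cocharacter, acts tamely. Indeed, non-proportional weights stay non-proportional on it.

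\begin{defi}
Let $\Omega$ be open in $\t$ or in an affine line in $\t$. A {\it cover} over $\Omega$ consists of a reduced branched covering $\Sigma\to\Omega$ of degree $n(X)$, a principal $M$-bundle $\Gamma\to\Sigma$, and a holomorphic function $Z:\Gamma\to\C$ such that
$$Z(\gamma+\chi)=Z(\gamma)+2\pi i\chi(\lambda),\qquad \gamma\in\Gamma_\lambda,\ \chi\in M .$$
It is {\it separated} on a line if $Z(\gamma)-Z(\delta)$ does not vanish identically on that line for local branches $\gamma,\delta$ lying over different sheets of $\Sigma$.
\end{defi}

The numbers $Z(\gamma)$ are called {\it values}. The points of nearby fibres that are close to $\gamma\in\Gamma_\lambda$ form the {\it cluster} of $\gamma$. Embed $\Gamma_\lambda$ equivariantly into $M_\R\times\R$ and let $d$ be the Euclidean distance. On nearby fibres $d$ denotes the distance between the clusters. Given a {\it direction} $\theta\in\R$, the {\it height} of $\gamma$ is $h(\gamma)=\Im(e^{-i\theta}Z(\gamma))$. The words left and right refer to $\Re(e^{-i\theta}Z)$.

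\begin{defi}
A {\it prehelix} at $\lambda$ in the direction $\theta$ consists of the following data, compatible with twisting by characters.
\begin{enumerate}
\item Subcategories $\D_\gamma$, $\gamma\in\Gamma_\lambda$, which generate $\D$, such that $\D_{\gamma+\chi}=\D_\gamma\otimes\chi$, and $\Hom(\D_\gamma,\D_\delta)=0$ for $\gamma\ne\delta$ unless $h(\gamma)>h(\delta)$.
\item A full exceptional collection in each $\D_\gamma$, indexed by the cluster of $\gamma$ at a nearby point and ordered by decreasing height.
\end{enumerate}
\end{defi}

Collections are transported by the usual {\it mutation rule}: when two heights cross, the object on the right is kept and the other one is mutated through it. Up to translation, only finitely many spaces $\Hom(\D_\gamma,\D_\delta)$ are nonzero. So condition (1) is open, and near $\lambda$ mutations occur only inside the blocks $\D_\gamma$.

A prehelix is a {\it helix} if two more conditions hold. Transport along small loops must fix the collections. Moreover, if two distinct points of a nearby fibre have the same value, their objects must be orthogonal. Both conditions are automatic when $\Sigma$ is unramified over $\lambda$. A helix induces helices at all nearby points.

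A helix at $\lambda=0$ gives a full exceptional collection in $D^b(X)$. Indeed, there the heights do not change under twisting, while $\Hom_X(E,E')=\bigoplus_\chi\Hom_\D(E,E'\otimes\chi)$.

Call $\lambda$ {\it real} if $\lambda\in\C\cdot\t_\R$. Then the values lie on at most $n(X)$ parallel lines. As long as $\theta$ is transversal to these lines, we can {\it rotate} a helix: at a tie of heights each block is mutated through the blocks to its right.

\begin{defi}
Let $T$ have rank one and let $D\subset\t=\C$ be a disc centred at $0$. A cover over $D$ is {\it good} if the following data exist. For each sign and each $\tau\in D\setminus0$ with $|\arg(\pm\tau)|<3\pi/4$ there is a helix, given up to rotation in the range $|\theta-\arg(\pm\tau)|<\pi/2$. There is also a helix at $0$. Each of these helices induces those at nearby points.
\end{defi}

Now let $T$ have rank two. Over non-real points we replace helices by vanishing cycles. Let $\iota$ be the zero section of the total space of $\omega_X$. Then
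$$\Hom(\iota_*E,\iota_*E')=\Hom(E,E')\oplus\Hom(E',E)^*[-\dim X-1].$$
So $\iota_*$ takes exceptional objects to spherical ones, and mutations to spherical twists, see \cite{ST}.

Call $\lambda$ {\it general} if it is non-real and unramified, and $Z$ is injective on $\Gamma_\lambda$. Then the values form a discrete doubly periodic set. Paths in $\C$ are understood to avoid the values except at their ends.

A {\it system} at a general point assigns a spherical object $V(P)$ to each homotopy class of paths $P$ from a value to a base point. We impose the Picard--Lefschetz rule. When $P$ is pushed across a value, which cuts it into pieces $P',P''$, the object $V(P)$ changes by the twist along $V(P'')$ or by its inverse. Two systems are identified if on every finite set of paths they differ by an autoequivalence. So the base point does not matter.

For a path $P$ joining two values, let $\beta(P)$ be the dimension of $\Hom$ between the objects of its two halves. We require $\beta$ to be $M$-invariant. If $P_\pm$ pass on the two sides of a value, the triangle defining the twist gives
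\begin{equation}\label{skein}
|\beta(P_+)-\beta(P_-)|\leqslant\beta(P')\beta(P'').
\end{equation}
Systems are transported along paths of general points by isotopy. Let $|P|$ denote the length of $P$.

\begin{Lem}\label{Lem:induce}
A helix at $\lambda$ induces systems at all nearby general points. They are related by isotopy and are fixed by the braids of small loops. There is a constant $C$ such that, for all paths $P$ from $Z(\gamma)$ to $Z(\delta)$,
\begin{equation}\label{support}
\beta(P)\neq0\ \Longrightarrow\ d(\gamma,\delta)\leqslant C|P|.
\end{equation}
The systems do not change when the helix is mutated at a tie.
\end{Lem}
\begin{proof}
Denote the exceptional objects by $E_\delta$. Take a finite subset $I$ of the fibre, and cut the plane along the rays going left from $Z(\delta)$, $\delta\in I$. For $P$ starting at $Z(\gamma)$, define $V_I(P)$ as follows. Start with $\iota_*E_\gamma$. Whenever $P$ crosses the cut of $\delta$ upwards, apply the twist along $\iota_*E_\delta$; for a downward crossing apply its inverse. This is the usual system of a finite exceptional collection, and it is compatible with braids.

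There are $a,\varepsilon>0$ such that different blocks with nonzero $\Hom$ have distance at most $a$ and height difference at least $\varepsilon$. A twist acts trivially on an orthogonal object. Hence only the points $\delta$ with $d(\gamma,\delta)\leqslant a|P|/\varepsilon$ affect $V_I(P)$. So $V_I(P)$ stabilizes as $I$ grows, and \eqref{support} holds. For paths of bounded length one set $I$ serves at all nearby points. When $\lambda$ is real, the braids in the statement are those of such a set $I$.

Finally, at a tie there are arbitrarily large finite sets $I$ containing, with each point, the points through which it is mutated. For these sets the two helices give the same $V_I$.
\end{proof}

\section{A continuity principle}
In this section $T$ has rank two and $(\tau,t)$ are linear coordinates on $\t$ defined over $\R$. We work near points with $t>0$.

\begin{defi}
A {\it structure} on a cover consists of systems at all general points and helices at all real points. The helices are given up to rotation in the range $|\theta|<\pi/2$. Each helix must induce the data at nearby points. Near a non-real point the systems must be related by isotopy, be fixed by the braids of small loops, and satisfy \eqref{support}.
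\end{defi}

\begin{Prop}\label{Prop:Hartogs}
Let $D$ be a closed disc centred at $\tau=0$, and $0\leqslant a<b$. Consider a cover near $D\times[a,b]$ which is unramified over $\partial D\times[a,b]$ and separated on the line $t=a$. Suppose that a structure is given near the points with $t>0$ of
$$(D\times\{b\})\cup(\partial D\times[a,b]),$$
and that \eqref{support} holds uniformly near $\partial D\times[a,b]$.
\begin{enumerate}
\item The structure extends to all points of $D\times[a,b]$ with $t>0$.
\item If $a=0$ and the line $t=0$ is the Lie algebra of a subtorus with finitely many fixed points, then the cover induced on this line is good. Its helices on the real axis are the limits of those of the structure.
\end{enumerate}
\end{Prop}

The cover is separated on all but countably many lines $t=\mathrm{const}$. Bending $[a,b]$ slightly in the complex plane, we may assume that it is separated on all the lines we meet. This changes nothing below, so we keep the notation.

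For a pair $e=(\gamma,\delta)$ of distinct points of a fibre and a function $\varphi$, put $\varphi(e)=\varphi(\gamma)-\varphi(\delta)$. A pair at a general point is {\it active} if $\beta\ne0$ on some path following the straight segment between the two values. The path may pass intermediate values on either side.

\begin{Lem}\label{Lem:tight}
If $\beta(P)\neq0$, then the ends of $P$ are joined by a chain of active pairs $e_j$ with $\sum|Z(e_j)|\leqslant|P|$.
\end{Lem}
\begin{proof}
Pull $P$ tight. If it is not straight, it wraps around some value by an angle greater than $\pi$. Push it across this value. By \eqref{skein}, $\beta$ is nonzero either on the new path or on both pieces. Now use induction on the length of the tight path, which ranges over a discrete set, and then on the total wrapping angle.
\end{proof}

\begin{Lem}\label{Lem:max}
Let a structure be given near a closed disc $U$ in a line $t=\mathrm{const}$, with no branch points on $\partial U$. Let $\varphi$ be a holomorphic function on the unramified part of $\Gamma|_U$ such that $\varphi(\gamma+\chi)-\varphi(\gamma)$ depends only on $\chi$ and $\tau$. If $|\varphi(e)/Z(e)|$ is bounded on active pairs, then its supremum is approached at $\partial U$.
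\end{Lem}
\begin{proof}
Let $\Delta$ be a polynomial vanishing exactly at the branch points, to high order. For $\varepsilon>0$ consider
$$N(\tau,e)=|\Delta(\tau)|^\varepsilon\,|\varphi(e)|\,|Z(e)|^{-1-\varepsilon}$$
on the closure of the set of active pairs. It tends to zero at the branch points and as $|Z(e)|\to\infty$. Away from the branch points, \eqref{support} bounds $|Z(e)|$ from below. It also leaves locally only finitely many $e$ with bounded $|Z(e)|$, up to translation. So $N$ attains its maximum, which we may assume to be positive. Suppose this happens at $(\tau_0,e)$ with $\tau_0\notin\partial U$.

We claim that $e$ is active at all general points near $\tau_0$. There $\beta$ is computed, on paths of bounded length, from one finite set of values. This is true even for real $\tau_0$, by Lemma \ref{Lem:induce}. By \eqref{skein}, $e$ can cease to be active only when a value crosses its path and $\beta$ is nonzero on both pieces.

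Suppose this occurs arbitrarily close to $\tau_0$. Apply Lemma \ref{Lem:tight} to the pieces and pass to the limit. We get a chain $e_1,\ldots,e_k$ in our closure, with $k\geqslant2$, $\sum\varphi(e_j)=\varphi(e)$ and $\sum|Z(e_j)|\leqslant|Z(e)|$. Then $\sum|Z(e_j)|^{1+\varepsilon}<|Z(e)|^{1+\varepsilon}$. Hence $N(\tau_0,e_j)>N(\tau_0,e)$ for some $j$, a contradiction.

So the harmonic function $\log N(\cdot,e)$ has a local maximum and is constant near $\tau_0$. Thus the set of $\tau$ at which the maximum is attained is open and closed, and it reaches $\partial U$. It remains to let $\varepsilon\to0$.
\end{proof}

In the next two lemmas we assume that the structure has been extended to $D\times(t_0,b]$.

\begin{Lem}\label{Lem:uniform}
Near each $\lambda_0\in D\times\{t_0\}$, inequality \eqref{support} holds uniformly for $t>t_0$, with $d$ the distance on $\Gamma_{\lambda_0}$.
\end{Lem}
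\begin{proof}
Let $\Delta$ be a high power of an equation of the branch curve. Apply Lemma \ref{Lem:max} on the discs $D\times\{t\}$ to the two components of $\Delta\,dZ$. On each disc the ratio is bounded. For pairs in different clusters this follows from \eqref{support}, and for pairs in one cluster from the choice of $\Delta$. On $\partial D$ the bound is uniform in $t$. Therefore, on compact sets missing the branch curve, all active pairs satisfy $|dZ(e)|\leqslant C|Z(e)|$.

Now $dZ(\gamma+\chi)=dZ(\gamma)+2\pi i\chi$. So $d(e)\leqslant C|Z(e)|$ for active pairs on one sheet, and $d(e)\leqslant C(|Z(e)|+1)$ for all active pairs. Choose a small circle around $\lambda_0$ in the line $t=t_0$ on which values on different sheets never coincide. On this circle we get $d(e)\leqslant C|Z(e)|$ for all active $e$ and all $t$ close to $t_0$.

Apply Lemma \ref{Lem:max} inside the circle to the coordinates of the embedding of $\Gamma_{\lambda_0}$, regarded as locally constant functions. It gives the same bound inside. Lemma \ref{Lem:tight} extends it to all paths.
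\end{proof}

\begin{Lem}\label{Lem:limit}
Consider a segment of unramified real points of $D\times[t_0,b]$ ending at $\lambda_0\in D\times\{t_0\}$. Suppose it carries a family of helices which induce the given systems at nearby points with $t>t_0$. Then, near its end, the family is induced by a helix at $\lambda_0$.
\end{Lem}
\begin{proof}
The values lie in a strip of bounded width, and our directions are transversal to it. Suppose two objects with nonzero $\Hom$ reach the same height. Follow the rays going right from their values until they leave the strip, and join them there. At a nearby general point this is a path of bounded length with $\beta\neq0$. By Lemma \ref{Lem:uniform}, such pairs belong to a fixed finite set of $M$-orbits.

It follows that ties do not accumulate under rotation. Rotate to a direction $\theta$ such that, at $\lambda_0$, equal heights imply equal values. The finitely many relevant height differences are Puiseux series along the segment. So no mutation occurs near its end, and the objects $E_\gamma$ are constant there.

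Suppose $\Hom(E_\gamma,E_\delta)\ne0$ and the two heights agree at $\lambda_0$. Pull the path above back between the two rays. By \eqref{skein} and Lemma \ref{Lem:uniform}, only a fixed finite set of values can change $\beta$ in the process. Those that stay between the rays tend to the common limit of $Z(\gamma)$ and $Z(\delta)$. So $\beta\neq0$ on paths of length tending to zero, and $\gamma,\delta$ lie in one cluster by Lemma \ref{Lem:uniform}. Grouping the objects by clusters, we obtain a prehelix at $\lambda_0$.

Let $H$ be the germ of the curve where two values of one cluster coincide. It does not contain the line $t=t_0$. Hence a line $t=t_1$, with $t_1>t_0$ close to $t_0$, meets every branch of $H$. The meridians in this line generate the local fundamental group of the complement of $H$. Transport our collections to the points of $H$ in this line, without crossing the real axis. They keep inducing the given systems.

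Each meridian fixes $V$ on the rays of a cluster, where $V$ equals $\iota_*E_\gamma$. So it fixes the objects $E_\gamma$. The required orthogonality holds at the points of $H$ with $t=t_1$, by \eqref{support}. It spreads along each punctured branch of $H$, where the type of the collision is constant. So the prehelix is a helix.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:Hartogs}]
(1) Let $t_0>0$. It is enough to extend the structure near each $\lambda_0\in D\times\{t_0\}$. The local extensions agree with one another because they agree for $t>t_0$. For real $\lambda_0$ use Lemma \ref{Lem:limit}.

For non-real $\lambda_0$, only finitely many curves near $\lambda_0$ carry collisions of values. As above, the local monodromy is generated by meridians with $t=t_1$. So it fixes the system, which therefore extends by isotopy. Surround the values at $\lambda_0$ by small discs. By Lemma \ref{Lem:uniform}, different clusters in one disc have orthogonal objects. This property is preserved by isotopy. A path leaving its disc has length bounded below, and $d(e)\leqslant C(|Z(e)|+1)$ for all pairs since $\lambda_0$ is not real. So \eqref{support} holds at $\lambda_0$. At nearby collisions it is carried along the branches, as in Lemma \ref{Lem:limit}.

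(2) Lemma \ref{Lem:limit} with $t_0=0$ gives helices at the points $(\tau,0)$ with $\tau\in\R$, including the origin. All points of the line $t=0$ are real. Starting from the two half-axes, the same lemma continues the helices along any segment in the two sectors, which are simply connected. Translates of a block by characters vanishing on the line have equal values, so they are orthogonal. Hence we get helices for the subtorus.
\end{proof}

\section{Envelopes}
Here we consider $\Gamma=X^T\times M$ and $Z(p,\chi)=u_p+2\pi i\chi(\lambda)$, where $\lambda$, $u_p$, $\theta$ are free parameters. Assume that no weight vanishes on $\sigma=\Re(e^{-i\theta}\lambda)$, and call weights positive or negative according to their sign on $\sigma$.

Let $C_p$ be the Bia{\l}ynicki-Birula cell whose cotangent weights at $p$ are the positive elements of $\Psi_p$. Let $\kappa_p$ be the sum of the negative ones. Order the cells so that all initial unions are open. Fibres of complexes are derived fibres. The following is a version of \cite{HL1}, Theorem 2.10.

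\begin{Lem}\label{Lem:env}
For generic parameters and each $\gamma=(p,\chi)$ there is a unique $E_\gamma\in\D$ with the following properties. It equals $\O_{C_p}\otimes\chi$ near $p$, and for $p'\neq p$ all weights $\chi'$ of $E_\gamma|_{p'}$ satisfy
\begin{equation}\label{window}
h(p',\chi')<h(\gamma)<h(p',\chi'-\kappa_{p'}).
\end{equation}
These objects, called {\rm envelopes}, form a helix. Locally in the parameters only finitely many envelopes occur, up to twist.
\end{Lem}
\begin{proof}
Compute $\Hom(E,E')$ by local cohomology along the cells. The cell $C_p$ contributes only if $\chi_1=\chi_2-\kappa_p+\nu$. Here $\chi_1$ is a weight of $E|_p$, $\chi_2$ is a weight of $E'|_p$, and $\nu$ is a sum of positive elements of $\pm\Psi_p$. This shows that the envelopes are exceptional, semiorthogonal and unique. They generate $\D$ by induction on the cells.

To construct $E_\gamma$, extend it over one cell $C_{p'}$ at a time. Take any extension. The top weight $\chi'$ of its fibre splits off as a quotient of its restriction to $C_{p'}$. Take the fibre of the resulting map to a sum of shifts of $\O_{C_{p'}}\otimes\chi'$. This removes $\chi'$ and adds only lower weights, none below $\chi'+\kappa_{p'}$. Repeating this step and its dual, we reach \eqref{window}. The number of steps and of choices is locally bounded.
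\end{proof}

Fix $c,K>0$. The parameters are {\it weakly coupled} if two conditions hold. First, $|\psi(\sigma)|>c|\psi(\lambda)|$ for all weights $\psi$. Second,
\begin{equation}\label{weak}
\Re\frac{u_{p'}-u_p}{\psi(\lambda)}>K
\end{equation}
whenever an irreducible $T$-stable curve joins $p$ to $p'$. Here $\psi$ is the primitive character on the ray of its cotangent weights at $p$.

\begin{Lem}\label{Lem:weak}
Given $c$, let $K$ be large. On the weakly coupled locus the envelopes are related by the mutation rule, and they give a helix at every $(\lambda,u)$ for generic $\theta$. In rank one this holds with $K=0$.
\end{Lem}
\begin{proof}
Normalize $\theta=0$ and $|\lambda|=1$. The object $E_\gamma$ changes only when an inequality \eqref{window} degenerates to an equality $h(\gamma)=h(\delta)$. We claim that $\delta$ then lies strictly to the right of $\gamma$.

This implies the lemma. Such ties disappear on varying $\theta$. At a generic tie $E_\delta$ does not change, since its support misses $p$. By the first paragraph of the previous proof, the new $E_\gamma$ lies in the subcategory generated by the old $E_\gamma$ and $E_\delta$. So it is the mutation. Other ties are resolved by perturbing $u$.

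Let $\chi'$ be a weight of $E=E_\gamma$ at $p'\neq p$. Let $A$ be the opposite cell of $p'$, an affine space whose coordinates have the negative weights. By the Koszul complex, $R\Gamma(A,E|_A)$ has a weight $\chi_1=\chi'+O(1)$. By \eqref{window}, all its weights have height below $h(\gamma)$, while those of the local cohomology at $p'$ have height above $h(\gamma)$. So $\chi_1$ occurs in $R\Gamma(A\setminus p',E|_A)$.

Order the rays of the coordinate weights by angle, and stratify $A\setminus p'$ by the first ray with a nonzero coordinate. Consider the stratum of the ray $-\psi$. Modulo $\psi$, the weights of the local cohomology along it are obtained from the weights of $E$ on the $T$-stable curves of this ray by adding vectors on one side of $\R\psi$. The side is determined by the angular order, which we may reverse. The weights on such a curve also occur at its other end $p''$. So, for a suitable order, \eqref{weak} gives an earlier fixed point $p''$ and a weight $\chi''$ of $E|_{p''}$ with
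$$\Re\frac{Z(p',\chi_1)-Z(p'',\chi'')}{\psi(\lambda)}>K .$$
The numerator has bounded imaginary part, and $\Re\psi(\lambda)>c|\psi(\lambda)|$. Hence
$$\Re Z(p',\chi')\geqslant\Re Z(p'',\chi'')+K|\psi(\lambda)|-O(1).$$
Iterating, we reach $p$ along a chain of at most $n(X)$ curves.

Fix a small $\varepsilon>0$. If $|\psi(\lambda)|\geqslant\varepsilon$ for some curve of the chain, the claim follows for large $K$. Otherwise the chain lies in one wall component $F$, and $\sigma$ is close to its wall. By uniqueness, near $F$ the object $E$ is the envelope on $F$, pulled back to the attracting set of $F$ and pushed forward. Then \eqref{window} can degenerate only for $\delta=(p',\chi+k\psi)$ with $k\in\Z$. For such $\delta$ the number $Z(\delta)-Z(\gamma)$ is real, and its quotient by $\psi(\lambda)$ has positive real part by \eqref{weak}. So it is positive. This last argument also settles rank one.
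\end{proof}

\section{Admissible families}
Fix nef equivariant line bundles $\L_0,\ldots,\L_3$ on $X$, with $\L_0$ ample. Let $\mu_p^j$ be the weight of $\L_j|_p$. We use parameters $q=(q_0,\ldots,q_3)$ with $0<|q_j|\leqslant1$ and with chosen logarithms. Put
$$s=q_0,\qquad q^d=\prod_jq_j^{\L_j\cdot d}\quad(d\in H_2(X)),\qquad m_p=-\sum_j\mu_p^j\log q_j .$$
All statements below are for small $s$, uniformly in the other parameters. For real $\psi\neq0$ we take $\arg\psi\in\{0,-\pi\}$.

First we define {\it toric models}. Let $F$ be $\P^1$ or a toric surface, with such line bundles and with its big torus $T_F$. Let $v_j$ generate the rays of the fan, with divisors $D_j$. For a fixed point $p\in D_j$ let $\psi_{p,j}\in\Psi_p$ be the weight dual to $v_j$. Denote by $S^v$ the character of the dual torus given by a cocharacter $v$. Put
$$x_j=e^{m_p(v_j)}S^{-v_j}\quad(p\in D_j),\qquad R=\C[q][x_j].$$
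Modulo $s$, this is the Stanley--Reisner ring of the fan over $\C[q_1,q_2,q_3]$.

Let $W$ be holomorphic near the locus $x=s=0$ of $\Spec R$. Assume that its linear part in $x$ at $s=0$ is $\sum a_jx_j$ with all $a_j\neq0$, and fix $\log a_j$. For small $\lambda$, the critical points in $\log S$ of
$$Z=W+\langle\log S,\lambda\rangle$$
form a cover. Away from the walls it has one sheet for each $p$, on which $\psi_{p,j}(\lambda)\approx a_jx_j$. Over a real chamber we label by $(p,0)$ the point with $\log x_j\approx\log\psi_{p,j}-\log a_j$. The toric model of a point is trivial.

Now let $T$ have rank two and act tamely on $X$. Let the line $t=0$ be rational and not a wall. Take $b>0$ so small compared with $D$ that $|\arg(\pm\psi(\lambda)/\tau)|<\pi/4$ on $\partial D\times[0,b]$ for all weights $\psi$, with a suitable sign.

\begin{defi}
A family of covers near $D\times[0,b]$, depending on $q$, is {\it admissible} if the following conditions hold.
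\begin{itemize}
\item[(A1)] The covers are separated on the line $t=0$.
\item[(A2)] On any compact set missing the complex walls they are unramified for small $s$. Over each real chamber a labelling $\Gamma=X^T\times M$ is given, and its analytic continuation satisfies $Z(p,0)=m_p(\lambda)+O(1)$ on such sets.
\item[(A3)] Let $\sigma_0$ be a wall point with $t$ close to $b$. On a disc of fixed radius around $\sigma_0$ in the line $t=\mathrm{const}$, the cover is a disjoint union over the wall components $F$. The part of $F$ is induced from a toric model of $F$ along $T\to T_F$, up to adding a function of $\tau$ to $Z$. This identification respects the labellings on both sides of $\sigma_0$.
\end{itemize}
\end{defi}

Along a $T$-stable curve of class $d$, the quotient $(m_{p'}-m_p)/\psi$ is a positive multiple of $-\log q^d$. So (A2) implies \eqref{weak}.

\begin{Prop}\label{Prop:good}
For an admissible family the cover on the line $t=0$ is good, and its helices near $\partial D$ are the envelopes.
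\end{Prop}

We begin the proof with the projective line.

\begin{Lem}\label{Lem:P1}
A toric model of $\P^1$ is good, and its helices near the boundary are the envelopes.
\end{Lem}
\begin{proof}
Let $p,p'$ have the weights $\psi,-\psi$. We use $\psi$ as the coordinate on $\t$. Here $x_1x_2=q^d$; put $Q=a_1a_2q^d$. For $|\psi|\geqslant K|Q|^{1/2}$ we have
$$Z(p',0)-Z(p,0)=\psi\,(\log(\psi^2/Q)+O(1)).$$
So for large $K$ Lemma \ref{Lem:weak} applies in this region.

On the remaining disc rescale $\psi$ and $Z$ by $Q^{1/2}$. Up to a function of $\psi$, the cover tends as $s\to0$ to
$$Z=x+x^{-1}-\psi\log x,\qquad \psi=x-x^{-1}.$$
We treat this limit in all directions $\theta$, since $Q$ may be complex. The result persists for small $s$. Indeed, the inequalities defining a helix are open and the branch points are simple. At a branch point the difference of values has order $3/2$, because $dZ=-\log x\,d\psi$.

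Let $\gamma_+,\gamma_-$ be the branches with $\log x=0,\pi i$ at $\psi=0$. Give them the objects $\O$ and $\ell$, where $\ell$ has degree one and has the weights $-\psi,0$ at $p,p'$. The only nonzero maps between different twists of these go from $\O$ and $\O\otimes(-\psi)$ to $\ell$, up to translation. Both spaces have dimension one. At $\psi=2i\sin\phi$ the corresponding differences of values are
$$4\bigl(\cos\phi+(\phi\mp\tfrac\pi2)\sin\phi\bigr).$$
They are positive for $|\phi|<\pi/2$. So we have a helix on this segment for $-\pi<\theta<0$.

At each end $\psi=\pm2i$ exactly one difference vanishes. The monodromy there is the cube of a half twist, which fixes an exceptional pair with one-dimensional $\Hom$. So the helix extends to the ends. Rotation at $\psi=0$ gives other pairs of consecutive line bundles, with maps between the same pairs of points. They too are helices on the whole segment.

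Any difference of values on different sheets has the form $\pm4(\sin a-a\cos a)$ with $\psi=\pm2i\cos a$. The equation $\tan a=a$ has only real roots. So there are no collisions off the segment, and transport defines the required families.

It remains to compare them with the envelopes. For real $\psi$ we have $\Im Z(\gamma_+)=0$ and $\Im Z(\gamma_-)=-\pi\psi$. Take $\theta<0$ close to zero.

As $\psi$ grows, $\gamma_-$ passes $\gamma_+-\psi$ on the left. So $\ell$ becomes the cone of $\O\otimes(-\psi)\to\ell$, which is $\O_{p'}$. For large $\psi$ we have $\gamma_+=(p,0)$ and $\gamma_-=(p',0)$.

As $\psi$ decreases, $\gamma_-$ passes $\gamma_+$ on the left. So $\ell$ becomes the cone of $\O\to\ell$, which is $\O_p\otimes(-\psi)$. For large $-\psi$ we have $\gamma_+=(p',0)$ and $\gamma_-=(p,-\psi)$.

In both cases the new collection is a helix for $\theta=0$ on the whole half-axis, and it consists of the envelopes.
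\end{proof}

If a circle acts on $F$ with a finite kernel, both the category and the induced cover split into mutually orthogonal translates. So goodness is unaffected.

\begin{Lem}\label{Lem:wall}
In the situation of (A3), suppose that the cover is separated on the line and that the toric models restrict to good covers, with envelopes near the boundary. Then the disc around $\sigma_0$ carries a structure. Near the right and left halves of the boundary it is given by the envelopes of the two adjacent chambers.
\end{Lem}
\begin{proof}
Change coordinates so that $\sigma_0=(0,1)$. Put $\zeta(p,\chi)=(m_p+2\pi i\chi)(\sigma_0)$. By (A3) this is a locally constant function on $\Gamma$ over the disc. Consider the auxiliary cover
$$Z(\tau,1)+(t-1)\zeta,\qquad t\geqslant1 .$$
On the two halves of the boundary circle it is weakly coupled for $\theta=\frac12\arg(\pm\tau)$ and all $t$. So it has envelopes there.

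Choose $\theta_0$ near zero such that different values of $\zeta$ have different heights. Repeat the construction of Lemma \ref{Lem:env} with these heights, replacing the cells by the attracting sets of the wall components. It embeds each weight part of each $D^b_T(F)$, for the subtorus of the wall, into $\D$. The images generate $\D$ and are semiorthogonal in the order of heights; see \cite{HL1}, Theorem 2.10. Images with equal $\zeta$ are orthogonal, since $\Re\zeta$ is strictly monotone along orbits.

Cover the disc by finitely many open sets on which the good covers have fixed helices, with directions close to $\theta_0$. Insert these helices into the images. Only finitely many $\Hom$'s are involved, up to twist. So for large $t$ we get helices for the auxiliary cover, related by mutations on overlaps. They define a structure near a disc $t=t_1\gg1$. The right and left families agree near $\tau=0$, and hence, by isotopy, along the imaginary axis.

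On the boundary of this disc the objects satisfy \eqref{window}, so they are the envelopes. By isotopy, the two halves of the boundary give the same systems on their overlaps for all $t$. Now apply Proposition \ref{Prop:Hartogs}(1) to $[1,t_1]$.
\end{proof}

The next lemma recognizes toric models. Let $k$ be a cocharacter of $T_F$ with finitely many fixed points, and $\tau$ the coordinate on its Lie algebra. We consider algebras finite and free over the holomorphic functions of $\tau,q$ near $\tau=s=0$. Auxiliary holomorphic parameters are allowed. Differentials are taken with $q$ and these parameters fixed.

\begin{Lem}\label{Lem:recognize}
Let $B$ be such an algebra whose reduction modulo $s$ is the $k$-equivariant cohomology of $F$. Let $R\to B$ be a homomorphism sending each $x_j$, modulo $s$, to a unit times the class of $D_j$. Suppose $W_0\in B$ satisfies $dW_0+\tau\,d\log S^k=e\,d\tau$ for some $e$, after inverting $q$. Then $W_0+\tau\log S^k$ is the restriction of a toric model to the line $\C k$.
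\end{Lem}
\begin{proof}
At the general points of the divisors $q_j=0$ the algebra $B$ is \'etale over the base, and $d\log S^k$ is regular. Since $B$ is Cohen--Macaulay, $e\in B$. Replace $S^k$ by $S^k\exp e$ and $W_0$ by $W_0-\tau e$, rescaling the $x_j$ by units. This does not change the function, and now $e=0$.

The $x_j$ embed the germ $\Spec B$ into $\Spec R$. For $F=\P^1$ this is an isomorphism, and we take $W=W_0$.

For a surface there is one linear relation among the classes $D_j$, and all its coefficients are nonzero. Lift it to a function $g$ vanishing on $\Spec B$. Modulo $s$, the equation $g=0$ defines a reduced curve with one branch for each fixed point. By flatness $\Spec B=\{g=0\}$. Extend $W_0$ to $\Spec R$. Along $\Spec B$ we have $dW_0+\tau\,d\log S^k=-e'dg$, and $e'\in B$ as before. Put $W=W_0+e'g$. Then $\Spec B$ consists of critical points of $W+\tau\log S^k$. This forces $a_j\ne0$, and comparison of degrees shows that there are no other critical points.
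\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:good}]
Assume first that the toric models in (A3) restrict to good covers. For given $q$, move $b$ slightly so that it avoids a countable set. Then the cover is separated on the line $t=b$, and this line is transversal to all collision curves at their smooth points. So a structure on $D\times\{b\}$ extends to a neighbourhood.

On the discs around the wall points use Lemma \ref{Lem:wall}. Cut the rest of $D\times\{b\}$ along the vertical lines through the wall points. On each closed piece, the weights positive on the corresponding chamber take values in a strictly convex cone of the closed right half-plane. So a neighbourhood of the piece is weakly coupled for suitable $\theta$, and Lemma \ref{Lem:weak} gives a structure there. Neighbouring pieces agree on the boundary of the wall disc, and hence along the cuts.

On the upper and lower halves of $\partial D\times[0,b]$ use the envelopes with $\theta=\arg\tau$, continued from $\tau>0$. Near the negative real point use the envelopes of its own chamber. All these agree with the structure at $t=b$, and hence with one another, by isotopy. By compactness \eqref{support} is uniform. So Proposition \ref{Prop:Hartogs}(2) applies.

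By Lemma \ref{Lem:P1}, this proves the proposition when no wall component is a surface.

Now consider a toric model of a surface $F$ occurring in (A3), and take the image of $\t$ as its line $t=0$. It is itself an admissible family for $T_F$. Condition (A1) is inherited from $X$, and (A2) is clear. Near a wall point of $D_j$ the function $x_j$ is a unit on the two sheets of $D_j$. On them $x_{j-1}\cdot x_{j+1}x_j^{D_j^2}=q^{[D_j]}$. So Lemma \ref{Lem:recognize} gives (A3), with the same labelling rule. The wall components of $F$ are points and lines. Hence its restriction to the line is good, which was our assumption.
\end{proof}

\section{Quantum cohomology}
In this section $X$ is spherical and $T$ is a general subtorus of rank two, as in Section 2.

\begin{Prop}\label{Prop:QH}
There is an admissible family of the following form. Let $\QH=H_T^*(X)\otimes\O$ near $\{s=0\}\subset\t\times\C^4$. It has a holomorphic commutative product, an element $f$, and a homomorphism $v\mapsto S^v$ from the cocharacters to the units of $\QH[q^{-1}]$. The cover is $\Sigma=\Spec\QH$, the points of $\Gamma$ are the logarithms of $S$, and $Z=f+\langle\log S,\lambda\rangle$.

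Moreover, suppose that $\L_j$, for $j=1$ or $2$, is the pull-back of an ample bundle under an equivariant birational morphism $X\to X_j$ with $X_j$ smooth. Then at $q_j=0$ the following hold.
\begin{enumerate}
\item The class $c_1(\L_j)$ acts by the classical product.
\item At $\lambda=0$ the element $f$ annihilates the point class. Its eigenvalue $0$ has multiplicity at least $n(X_j)$, with equality for $q_3=0$ and general values of the remaining parameters.
\end{enumerate}
\end{Prop}

We first construct the data as formal series in $s$. Normalize the equivariant parameters so that the first Chern class of a character $\chi$ is $-\chi$. Take the equivariant quantum product with Novikov monomials $q^d$ at the point $\xi=s\xi_0$, where $\xi_0\in H_T^{>0}(X)$ will be chosen later.

Expand the fundamental solution at $z=0$. In the fixed point basis it has the form $e^{U/z}R(z)$, where $R(z)$ is an invertible power series and $U$ is diagonal, see \cite{Gi}. The entry $U_p$ equals $\xi|_p$ modulo the Novikov variables. Put
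$$c_p=m_p(\lambda)-\sum_{\psi\in\Psi_p}(\psi\log\psi-\psi)+U_p .$$
Then $q_j\partial c_p/\partial q_j$ are the eigenvalues of quantum multiplication by $c_1(\L_j)$.

By \cite{Ir1}, Theorem 3.14 and Corollary 3.16, the fundamental solution intertwines the shift operator of a cocharacter $v$ with a diagonal difference operator. At $z=0$ the coefficient of the latter at $p$ is $e^{m_p(v)}\prod\psi^{-\psi(v)}$, up to a monomial in $q$ independent of $p$. Letting $z\to0$, we see that the normalized Seidel element $S^v$ has the eigenvalues $\exp(\partial_vc_p)$. By homogeneity, $c_p-\langle dc_p,\lambda\rangle$ are the eigenvalues of the Euler element, which we take as $f$. So the branches of $Z$ are the $c_p$. Our convention on $\arg\psi$ labels them.

\begin{Lem}\label{Lem:loc}
Complete $\QH$ at a wall point with $t=b$, and let $B$ be the factor of a wall component $F$. Let $k$ be the cocharacter along the $\tau$-axis. Then $B$, $S^k$ and $W_0=Z-\tau\log S^k$ satisfy the hypotheses of Lemma \ref{Lem:recognize} over the completed base. Here $\tau$ is measured from the wall, and terms depending only on the base are ignored. The labellings agree.
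\end{Lem}
\begin{proof}
We use two known results; see \cite{Ir3}, Theorems 62 and 64. The restriction of the equivariant Givental cone of $X$ to a fixed component $F$, expanded at $z=0$, lies on the cone of $F$ twisted by the inverse Euler class of the normal bundle, \cite{FL}. The quantum Riemann--Roch operator takes this twisted cone to the cone of $F$, \cite{CG}.

We apply them to the subtorus of the wall and keep the remaining circle as an equivariant parameter. That is, we apply them to the fibre classes of finite-dimensional approximations of its Borel construction.

The tangent spaces of the cones are spanned by the fundamental solutions. So we get a point $\xi_F$ of the completed equivariant cohomology of $F$, and a map of quantum $D$-modules from $X$ at $\xi$ to $F$ at $\xi_F$. At $s=0$ the polar part of the Riemann--Roch operator gives
$$\xi_F=-\sum(w\log w-w),$$
where $w$ runs over the normal Chern roots.

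At $z=0$ we obtain an algebra homomorphism from $B$ to the quantum cohomology of $F$ at $\xi_F$. Modulo $s$ it is the localization isomorphism, so it is an isomorphism. It sends $c_1(\L_0)$ to $c_1(\L_0)+s\partial_s\xi_F$. Therefore the functions $c_p$ of $X$ and of $F$ have the same derivative $s\partial_s$, up to a common term. Their terms independent of $s$ agree by the formula above, including the branches. So the functions agree.

Lift $\xi_F$ to $T_F$-equivariant cohomology. The Seidel elements of $T_F$ define a homomorphism from $R$ to the $T_F$-equivariant quantum cohomology of $F$. By the eigenvalue formula, $x_j$ reduces modulo $s$ to a unit times $D_j$. So this homomorphism is an isomorphism after completion. The form $df+\langle d\log S,\lambda\rangle$ of $F$ vanishes on every branch $c_p$. Since $R[q^{-1}]$ is smooth over the parameters, this form is zero after inverting $q$. Restricting to the line $\C k$ gives the lemma, with $e=0$.
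\end{proof}

\begin{Lem}\label{Lem:mult}
For very general $\xi_0|_{\lambda=0}$ the formal data satisfy (1) and (2).
\end{Lem}
\begin{proof}
At $q_j=0$ only curves contracted in $X_j$ are counted. This gives (1). No such curve passes through a general point, so $f$ annihilates the point class.

Let $X'\to X_j$ be any smooth projective equivariant modification. Consider its big quantum product, counting only curves contracted in $X_j$, at the generic point. Let $a$ be the pull-back of the ample class. The operator $a^{\dim X}$ has rank one, with image spanned by the point class. So it is nonzero on exactly one generalized eigenspace of the Euler element. Let $N(X')$ be the dimension of this eigenspace. Clearly $N(X_j)=n(X_j)$.

By \cite{Ir2}, Theorem 1.1, the quantum $D$-module of a blow-up along a smooth centre is the direct sum of that of the base and of copies of that of the centre. This holds after an extension of scalars and an invertible change of variables. Set the Novikov variables of the curves not contracted in $X_j$ to zero. At $z=0$ the decomposition then respects the Euler elements and multiplication by $a$. Moreover, $a^{\dim X}$ vanishes on the centre. So $N$ is invariant under blow-ups.

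By equivariant weak factorization \cite{AKMW}, $N(X)=n(X_j)$. A nonzero series stays nonzero after substituting $\xi=s\xi_0$ for very general $\xi_0$. Indeed, the components of $\xi_0$ of degree two separate the curve classes. This proves (2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:QH}]
Choose $\xi_0|_{\lambda=0}$ as in Lemma \ref{Lem:mult}. Add to $\xi_0$ a high power of $\tau$ times a class separating the fixed points on the line $t=0$. Then for $p\neq p'$ the coefficient of $s$ in $\partial_\tau^2(c_p-c_{p'})$ is nonzero on this line, for all $q_1,q_2,q_3$.

We do not need the quantum product to converge, because we can approximate it. Let $A$ be the henselization of $\C[\lambda,q]$ along $s=0$. For each wall point with $t=b$, let $A'$ be the henselization along $s=0$ and this point. Both rings consist of convergent series.

The structure constants, $f$ and the $S^v$ solve finitely many polynomial equations in $\widehat A$. These express the algebra axioms, multiplicativity, (1), and the equalities in (2). The idempotents of the factors $B$, the elements $x_j$, and the remaining data of Lemma \ref{Lem:loc} solve further polynomial equations in $\widehat{A'}$. The condition on $W_0$ is polynomial, because $dW_0+\tau\,d\log S^k=df+\langle d\log S,\lambda\rangle$.

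By Popescu's theorem \cite{Po}, this nested system has solutions in $A$ and $A'$ congruent to the formal one to any given order. Indeed, first approximate the local unknowns in the henselization of $\widehat A$. They are then defined on an \'etale neighbourhood given by finitely many elements of $\widehat A$, subject to finitely many relations. Approximate these elements together with the global unknowns.

For a sufficiently close approximation the leading terms are unchanged. This gives (A1) and the equality in (2). Away from the walls each eigenvalue of $S^v$ is a monomial in $q$ times a unit. Its leading term shows that the monomial is $e^{m_p(v)}$. This gives (A2). Lemma \ref{Lem:recognize} gives (A3).
\end{proof}

\section{Proofs of Theorems \ref{Thm_main} and \ref{Thm_fec}}
\begin{proof}[Proof of Theorem \ref{Thm_fec}]
If the image of a maximal torus has rank at most one, the variety is a point, $\P^1$ or a toric surface, and the claim is classical. Otherwise Propositions \ref{Prop:QH} and \ref{Prop:good} give a helix at $0$, hence a full exceptional collection. Demazure embeddings are smooth by \cite{Lo}.
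\end{proof}

We turn to Theorem \ref{Thm_main}, assuming $\dim Y>0$. Choose a projective equivariant completion $\overline Y$, and smooth projective equivariant completions $\overline Y_j\to\overline Y$ of the resolutions.

There is a sequence of blow-ups of $\overline Y_1$ along smooth invariant centres after which the map to $\overline Y_2$ is regular. Blow up the same centres in $\overline Y_1\times\P^1$, inside the successive strict transforms of the fibre over $0$. Call the result $X_1$. Define $X_2$ in the same way from $\overline Y_2\times\P^1$, using the fibre over $\infty$. The map $X_1\dashrightarrow X_2$ is regular near the strict transform of the fibre over $0$, and its inverse is regular near that of the fibre over $\infty$.

Let $X$ be a functorial resolution of the graph, with projections $\pi_j:X\to X_j$. These are spherical $G\times\C^*$-varieties over $\overline Y\times\P^1$. Choose a general cocharacter $k$ close to that of the factor $\C^*$. With a suitable sign, $\pi_1$ is an isomorphism near the fixed point with open cell for $k$. Likewise $\pi_2$ is an isomorphism near the fixed point with open cell for $-k$.

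Let $\L_1,\L_2,\L_3$ be the pull-backs of ample bundles on $X_1$, $X_2$ and $\overline Y\times\P^1$. Take $\C k$ as the line $t=0$. From now on equivariance refers to $k$. By Propositions \ref{Prop:QH} and \ref{Prop:good}, the cover on this line is good for every $q$.

Its helices are obtained from the envelopes by transport along any path in the sector avoiding collisions. So they vary with $q$ by the mutation rule. A loop around $q_j=0$ relabels the points by the weights $\mu_p^j$. Hence it tensors the envelopes, and so all the helices, by $\L_j^{\pm1}$.

At $\tau=0$ the values are the eigenvalues of $f$. Enclose them in disjoint discs and join the discs to infinity by disjoint paths. The helix at $0$ then gives a semiorthogonal decomposition of $D^b(X)$ indexed by the discs. It is constant as long as the eigenvalues stay in their discs. If they do so along a loop around $q_j=0$, the components are invariant under $\L_j$. They are then linear over the variety from which $\L_j$ comes, since the powers of an ample bundle generate its perfect complexes.

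Fix a general small $s$. Let $j\in\{1,2\}$. Take $q_j,q_3$ small and the remaining parameter general. Then exactly $n(X_j)$ eigenvalues lie in a small disc around $0$. Since $\arg s$ is general, we may assume that the other eigenvalues stay away from the imaginary axis. Let $\A_j$ be the component of this disc. It is $X_j$-linear and has a full exceptional collection of length $n(X_j)$.

\begin{Prop}\label{Prop:cluster}
There is an object $E\in\A_j$ such that $\pi_j^*(-)\otimes E$ is an equivalence $D^b(X_j)\to\A_j$.
\end{Prop}

We give the proof for $j=1$, using $\tau>0$; for $j=2$ use $\tau<0$. Write $\pi=\pi_1$, and let $\A$ denote $\A_1$ or its equivariant version. The {\it level} $\mu_x$ of a fixed point $x\in X_1$ is the weight of the ample bundle at $x$. Let $X_{\geqslant\mu}$ and $X_{>\mu}$ be the closed unions of the cells of $X_1$ of level at least $\mu$ and greater than $\mu$.

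\begin{Lem}\label{Lem:levels}
The equivariant category $\A$ is generated by an exceptional collection $E_x\otimes\chi$ ordered by height, with one $E_x$ for each fixed point $x$ of $X_1$. The objects with $\mu_x\geqslant\mu$ generate the part of $\A$ supported over $X_{\geqslant\mu}$. The object $E$ of the open cell is generically a line bundle.
\end{Lem}
\begin{proof}
By Proposition \ref{Prop:QH}(1), for $|q_1|\leqslant|\tau|^N$ with large $N$, the eigenvalues of $c_1(\L_1)$ split the cover according to levels. On the part of level $\mu$ the function $q_1^\mu S^k$ is a unit, as (A2) shows. So on this part
\begin{equation}\label{level}
Z=-\mu\tau\log q_1+Z_\mu ,
\end{equation}
where $Z_\mu$ has a limit as $q_1\to0$. Increasing $N$, we may assume that for $|q_1|\leqslant|\tau|^N$ it differs from this limit by $o(|\tau|)$ as $\tau\to0$.

Work with real $\tau$ and $\theta$ near $0$. By the mutation rule, the subcategory generated by the objects to the right of a vertical line does not change as long as no value crosses the line.

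Fix a small $\rho>0$ and let $q_1$ be much smaller. By \eqref{level}, vertical lines separate the levels all the way from the boundary to $\tau=\rho$. At the boundary the objects are the envelopes. So at $\tau=\rho$ the objects of level at least $\mu$ generate the complexes supported over $X_{\geqslant\mu}$. The lowest level has one sheet, and its object is generically a line bundle.

Choose $\arg q_1$ so that at $\tau=\rho$ heights of different levels differ by at least a fixed multiple of $\rho$. This is possible because there are finitely many sheets. Now increase $|q_1|$ to $\rho^N$. By \eqref{level} the heights change by $o(\rho)$. So no mutation between different levels occurs, and the description of supports remains true.

For $|q_1|=\rho^N$ and $0\leqslant\tau\leqslant\rho$ we have $|\tau\log|S^k||=O(\rho|\log\rho|)$. So $\Re Z$ stays close to the real parts of the eigenvalues of $f$ at $\tau=0$. Two vertical lines close to the imaginary axis are therefore not crossed as $\tau$ goes from $\rho$ to $0$. Thus $\A$ is the subquotient between these lines. The images of the $n(X_1)$ orbits of objects between them form an exceptional collection in $\A$. By $X_1$-linearity they satisfy the statement about supports.

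By Proposition \ref{Prop:QH}(2), the sheet of lowest level is among them. Indeed, at $q_1=0$ its eigenvector is the class of the fixed point with open cell, which specializes to the point class. So $\A$ has full support. Consider the quotient of the part over $X_{\geqslant\mu}$ by the part over $X_{>\mu}$. It is a direct sum of nonzero categories indexed by the cells of level $\mu$. Each exceptional object lies in one summand. By counting, each cell gets exactly one orbit.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:cluster}]
Let $\mathsf S$ be the Serre functor of $\A$ relative to $X_1$. It is tensoring by $\omega_\pi$ followed by the right adjoint to the inclusion of $\A$. It is an $X_1$-linear autoequivalence. Put $\mathcal H(A,A')=R\pi_*R\mathcal Hom(A,A')$. Then $\mathcal H(A,A')^\vee\cong\mathcal H(A',\mathsf SA)$.

{\it Step 1. Over $X_1\setminus X_{>\mu_x}$ we have $\mathsf SE_x\cong E_x$ up to shift.} Over this open set the twists of $E_x$ generate the objects supported over the cell of $x$. Let $a\leqslant a'$ be the extreme twists occurring in $\mathsf SE_x$. Then $\Hom(\mathsf SE_x\otimes(a-a'),\mathsf SE_x)\neq0$. Since $\mathsf S$ is an equivalence, $a=a'$. So $\mathsf SE_x$ is a shift of $E_x\otimes a$.

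Let $e(y)$ be the character of the fibre of $\mathcal H(E,E)$ at $x$. The object $E\otimes\pi^*\O_x$ is supported over the cell. So duality gives $e(y^{-1})=\pm y^ae(y)$. We have $e(1)=1$. The determinant of $\mathcal H(E,E)$ is equivariantly trivial, since $\pi$ is an isomorphism outside codimension two in $X_1$. Hence $e'(1)=0$, and so $a=0$.

{\it Step 2. We have $\mathsf SE\cong E$.} Perturb the heights so that they are distinct. Let $\A_{\geqslant h}$ be generated by the objects of height at least $h$. We claim that $A\in\A_{\geqslant h}$ if and only if, for each $E_x\otimes\chi$ of height less than $h$, there are no maps from it to $A$ over $X_1\setminus X_{>\mu_x}$.

Indeed, restriction to this open set is the quotient by a subcollection, and the remaining objects stay an exceptional collection. This proves necessity. For sufficiency, test against the lowest object occurring in $A$.

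By Step 1 the condition is invariant under $\mathsf S$. So $\mathsf S$ preserves every $\A_{\geqslant h}$, and hence fixes each object of the collection up to shift. For $E$ the shift is zero, as one sees at the generic point.

{\it Step 3. We have $\mathcal H(E,E)=\O$.} The Jacobian section of $\omega_\pi$ gives an equivariant map $E\to\mathsf SE$. It is generically nonzero. By Step 2 and exceptionality it is an isomorphism. This means that the trace form
$$\mathcal H(E,E)\otimes\mathcal H(E,E)\to R\pi_*\O_X=\O$$
is perfect.

Let $B$ be the cohomology algebra of the fibre of $\mathcal H(E,E)$ at any point $x\in X_1$. The trace of an element of $B$ is its supertrace on $E|_y$, for any $y\in\pi^{-1}(x)$. So the trace vanishes on the radical of $B$. Since the form is perfect, $B$ is semisimple.

Lift primitive idempotents to the completion at $x$. They split $E$ into summands whose endomorphism complexes have fibre $\C$, and so equal $\O$. Each summand is therefore generically nonzero. Since $E$ is generically a line bundle, there is only one.

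{\it Step 4.} By Step 3, $\pi^*(-)\otimes E$ embeds $D^b(X_1)$ into $\A$. By Step 2 its image is $\mathsf S$-invariant. So its left and right orthogonals coincide, and $\A=D^b(X_1)\oplus\A'$. Each member of the full exceptional collection of $\A$ lies in one summand. Its length is $n(X_1)$, the rank of $K_0(X_1)$. Hence $\A'=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_main}]
Consider the eigenvalues of $f$ at $\lambda=0$, $q_3=0$ as functions of $(q_1,q_2)$. Their multiplicities are constant outside a proper analytic subset. Choose a path in its complement, avoiding the coordinate axes, from the region where $\A_1$ is defined to the region where $\A_2$ is defined. Along the path enclose the distinct eigenvalues in small disjoint moving discs.

Now give $q_3$ a nonzero value so small that the eigenvalues stay in these discs, whatever $\arg q_3$ is. We obtain semiorthogonal decompositions of $D^b(X)$ which are linear over $\overline Y\times\P^1$. Along the path they change by mutations, which are linear equivalences between components.

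Exactly one component $\A_*$ is nonzero at the generic point. At the first end of the path choose the decomposition to refine the one defining $\A_1$. Then $\A_*$ is a component of $\A_1$. At the other end it is likewise a component of $\A_2$. By Proposition \ref{Prop:cluster}, $\A_*$ embeds as a linear admissible subcategory into both $D^b(X_1)$ and $D^b(X_2)$.

Over $Y\times\C^*$ all our varieties are products with $\C^*$. By base change \cite{Ku} we may restrict to $Y\times\{y\}$ for a general $y\in\C^*$. We get a nonzero category which is a $Y$-linear admissible subcategory of both $D^b(Y_1)$ and $D^b(Y_2)$.

Suppose $Y_j$ is crepant. Then $\omega_{Y_j}$ is trivial locally over $Y$. By Grothendieck duality any $Y$-linear semiorthogonal decomposition of $D^b(Y_j)$ is completely orthogonal. Since $Y_j$ is connected, it is trivial. So our subcategory is all of $D^b(Y_j)$. Both assertions of the theorem follow.
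\end{proof}

\end{document}
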